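\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title[Equality in Zhang's theorem on successive minima]{Equality in Zhang's theorem on successive minima\\ and a converse to the Szpiro--Ullmo--Zhang theorem}
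\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cases of equality in Zhang's theorem on successive minima for metrics which are smooth at one archimedean place, and for all continuous semipositive metrics on curves. For smooth metrics we also show that the hypothesis of the Szpiro--Ullmo--Zhang theorem is necessary, and that small points either concentrate on a set of curvature measure zero or equidistribute at every place.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal, geometrically integral projective variety of dimension $d\geq 1$ over a number field $K$. Let $\overline L$ be an ample line bundle on $X$ with a continuous semipositive adelic metric. Zhang's theorem \cite{ZhPos,ZhSmall} compares the normalized height $h(X)$ with the successive minima $\zeta_1\geq\cdots\geq\zeta_{d+1}$ of the height function:
\begin{equation}\label{eq:Zhang}
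\zeta_1\;\geq\;h(X)\;\geq\;\frac{\zeta_1+\cdots+\zeta_{d+1}}{d+1}.
\end{equation}
A generic sequence of algebraic points is \emph{small} if its heights tend to $\zeta_1$. When the first inequality is an equality, the Galois orbits of such a sequence equidistribute at each place $v$ towards the Monge--Amp\`ere measure $\mu_v$, by the theorem of Szpiro, Ullmo and Zhang \cite{SUZ} in the form due to Yuan \cite{Yuan}. This leaves two questions.

\begin{quote}
When is the second inequality an equality? Can small points equidistribute towards the Monge--Amp\`ere measure when the first inequality is strict?
\end{quote}

The following facts are known.
\begin{enumerate}
\item The first inequality is an equality if and only if all the minima coincide (cf.\ \cite[Theorem~6.6]{BaOk}).
\item For toric metrics on toric varieties, the minima and the limit measures are described by convex analysis (cf.\ \cite{BPS,BPRS}).
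\item In the setting of the Fekete--Szeg\H o theorem, the second inequality can be an equality while the first is strict, and small points can then equidistribute towards $\mu_\infty$ (cf.\ Example~\ref{ex:disc}).
\end{enumerate}
To our knowledge, neither question has been answered for general varieties. We answer both for smooth metrics, a class which includes those of the N\'eron--Tate and Fubini--Study heights.

For an archimedean place $\sigma$, consider all weak limits of Galois orbits of small generic sequences on $X_\sigma(\CC)$. Let $S_\sigma$ be the closure of the union of their supports.

\begin{Theorem}[cf.\ Theorem~\ref{thm:equality}]\label{intro:A}
Assume that the metric is smooth at an archimedean place $\sigma$, and that the minima are not all equal. Then both inequalities in \eqref{eq:Zhang} are strict, and $\mu_\sigma(S_\sigma)<1$. In particular, no small generic sequence equidistributes towards $\mu_\sigma$.
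\end{Theorem}

\begin{Theorem}[cf.\ Theorem~\ref{thm:distribution}]\label{intro:B}
Assume that the metric is smooth at $\sigma$. Then either $\mu_\sigma(S_\sigma)=0$, or small generic sequences equidistribute at every place and the limit at $\sigma$ is the normalized restriction of $\mu_\sigma$ to $S_\sigma$.
\end{Theorem}

On curves we need no smoothness. Theorem~\ref{thm:curve} shows that equality with distinct minima occurs only for metrics of the kind met in capacity theory.

The proofs use the product formula in the manner of Chen and Moriwaki \cite[Lemma~1.1]{CM}, who showed that a small section has norm one on the essential support of the points of non-positive height. A section which is exactly optimal need not exist, as they also showed. We replace it by a plurisubharmonic limit of almost optimal sections, whose existence is due to Balla\"y \cite{BaMin}; on $\PP^1$, compare the duality theorem of \cite{BMQS}. This limit is maximal on $S_\sigma$, and also on $\Supp\mu_\sigma$ in the case of equality. On the other hand, it has a pole at every point of height less than $\zeta_1$. A theorem of Di Nezza and Trapani \cite{DT} converts the size of the set of maxima into Monge--Amp\`ere mass. Full mass excludes poles, which gives Theorem~\ref{intro:A}. Positive mass lets us verify the criterion of Balla\"y and Sombra \cite{BS}, which gives Theorem~\ref{intro:B}.

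We do not settle the equidistribution problem in the case $\mu_\sigma(S_\sigma)=0$, where both behaviours occur. See Section~\ref{sec:examples} and Question~\ref{question}.

\renewcommand{\thesubsubsection}{\arabic{subsubsection}}
\subsection*{Conventions and terminology}

\subsubsection{}
For a place $v$ of $K$, put $n_v=[K_v:\QQ_v]/[K:\QQ]$, and let $X_v^{\an}$ be the analytification of $X$ over $\CC_v$. Let $\delta_{x,v}$ be the uniform probability measure on the Galois orbit of $x\in X(\overline K)$, and put $\mu_v=c_1(\overline L)_v^d/(L^d)$. A sequence is \emph{generic} if each proper closed subset contains only finitely many of its terms.

Heights are absolute. For a subvariety $Y$ of dimension $e$, we put
\[
h(Y)=\frac{(\overline L{}^{e+1}\cdot Y)}{(e+1)(L^e\cdot Y)}.
\]
For $1\leq i\leq e+1$, the minimum $\zeta_i(Y)$ is the infimum of the numbers $t$ such that the points of $Y$ of height at most $t$ have a Zariski closure of dimension at least $e+1-i$. We write $\zeta_i=\zeta_i(X)$. Normalization does not change these numbers, so our results also apply to non-normal varieties.

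\subsubsection{}\label{cv:sections}
For a non-zero $s\in H^0(X,mL)$ with $m\geq1$, put
\[
\lambda(s)=-\frac1m\sum_v n_v\log\|s\|_{v,\sup},\qquad
\varphi_{s,v}=\frac1m\log\frac{\|s\|_v}{\|s\|_{v,\sup}}\leq0 .
\]
If $s(x)\neq0$, then
\begin{equation}\label{eq:point}
h(x)=\lambda(s)-\sum_v n_v\int\varphi_{s,v}\,d\delta_{x,v}.
\end{equation}
The induction formula for heights \cite{CLT} reads
\begin{equation}\label{eq:induction}
(d+1)h(X)=\lambda(s)-\sum_v n_v\int\varphi_{s,v}\,d\mu_v+d\sum_Y w_Y(s)\,h(Y).
\end{equation}
Here $Y$ runs over the prime divisors. The weights $w_Y(s)=\ord_Y(s)(L^{d-1}\cdot Y)/m(L^d)$ are non-negative and have sum $1$. Balla\"y's theorem \cite{BaMin}, which identifies the essential minimum with the asymptotic maximal slope, says that
\begin{equation}\label{eq:Ballay}
\sup_s\lambda(s)=\zeta_1 .
\end{equation}

\subsubsection{}\label{cv:resolution}
Fix a resolution $\pi:\widetilde X\to X$ over $K$ and an archimedean place $\sigma$. Put $M=\widetilde X_\sigma(\CC)$, and let $\theta$ be the curvature current of $\pi^*\overline L$ on $M$. We normalize $dd^c$ by $\theta+dd^c\varphi_{s,\sigma}=\frac1m[\dv\pi^*s]$. The metric is \emph{smooth at $\sigma$} if its pull-back to $M$ is $C^\infty$ for some choice of $\pi$, which we then make.

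The measure $\theta^d$ does not charge proper analytic subsets, and $\pi_*\theta^d=(L^d)\mu_\sigma$. Define $\widetilde S\subseteq M$ in the same way as $S_\sigma$. Then $\pi(\widetilde S)=S_\sigma$ and $\theta^d(\widetilde S)=(L^d)\mu_\sigma(S_\sigma)$.

\subsubsection{}\label{cv:psh}
Let $\theta$ be a smooth closed semipositive $(1,1)$-form with $\int\theta^d>0$ on a connected projective manifold $M$ of dimension $d$. For a $\theta$-plurisubharmonic ($\theta$-psh) function $u$, let $\MA(u)$ be the non-pluripolar product $\langle(\theta+dd^cu)^d\rangle$ of \cite{BEGZ}. We use the following results.
\begin{enumerate}
\item[(P1)] If $u\leq0$, then $\MA(u)$ and $\theta^d$ have the same restriction to $\{u=0\}$ (\cite{DT}).
\item[(P2)] If $\int\MA(u)\geq\int\theta^d$, then all Lelong numbers of $u$ vanish (\cite[Theorem~1.1]{DDL1}).
\item[(P3)] If $u_k$ increases to $u$ almost everywhere, then $\liminf\int\MA(u_k)\geq\int\MA(u)$ (\cite[Theorem~2.3]{DDL2}).
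\item[(P4)] If $\chi$ is a continuous weight on an ample $\QQ$-line bundle, then the largest psh weight $P\chi\leq\chi$ is continuous, and $(dd^cP\chi)^d$ is carried by $\{P\chi=\chi\}$ (\cite{Berman,BB}).
\end{enumerate}

\subsubsection{}\label{cv:BS}
We use the following case of \cite[Theorem~2]{BS}, which only requires $L$ to be big. Let $\rho_n:X_n\to X$ be normal modifications. Let $\overline Q_n$ be semipositive adelic $\QQ$-line bundles on $X_n$, with $Q_n$ big and $\rho_n^*\overline L-\overline Q_n$ effective. Let $r_n$ be the supremum of the numbers $r$ such that $Q_n-r\rho_n^*L$ is big. Assume that
\[
\bigl(\zeta_1-\inf h_{\overline Q_n}\bigr)/r_n\longrightarrow0 .
\]
Then, for each $v$, the measures $(\rho_n)_*c_1(\overline Q_n)_v^d/(Q_n^d)$ converge to a probability measure $\nu_v$, and $\delta_{x_k,v}\to\nu_v$ for every small generic sequence $(x_k)$.

\section{Extremal functions and contact sets}

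In this section the metric is only assumed to be continuous. We first show that a point of low height is a zero of large order of every almost optimal section. The argument is the usual estimate for the height of an evaluation map (cf.\ \cite{Bost}). For integer Chebyshev polynomials, the phenomenon is classical (cf.\ \cite{BE}).

\begin{Lemma}\label{lem:order}
Let $x\in\widetilde X(\overline K)$ and $t>h(\pi(x))$. There is $\tau>0$ such that $\ord_x(\pi^*s)\geq\tau m$ for every $m$ and every non-zero $s\in H^0(X,mL)$ with $\lambda(s)\geq t$.
\end{Lemma}

\begin{proof}
Since $\lambda(s)$ is invariant under finite extensions of $K$, we may assume that $x$ is rational. Put $2\varepsilon=t-h(\pi(x))$. Choose \'etale coordinates $z_1,\ldots,z_d$ centred at $x$ and a local frame $e$ of $\pi^*L$, all defined over $K$.

For each $v$, choose $0<r_v\leq1$ and $\varepsilon_v\geq0$ such that $z$ has an analytic inverse through $x$ on the open polydisc of radius $r_v$, and such that $e$ is a frame with
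\[
\|e\|_v\geq\exp(-\varepsilon_v)\|e(x)\|_v
\]
on this polydisc. By spreading out, we can take $r_v=1$ and $\varepsilon_v=0$ for almost all $v$. By shrinking the other radii, we can arrange that $\sum n_v\varepsilon_v\leq\varepsilon$ and $R:=-\sum n_v\log r_v>0$.

Write $\pi^*s=fe^m$. Let $c\in K^\times$ be a Taylor coefficient of $f$ of order $k=\ord_xf$. Cauchy's inequality gives
\[
|c|_v\,r_v^k\leq\|s\|_{v,\sup}\exp(m\varepsilon_v)\|e(x)\|_v^{-m}.
\]
The product formula then yields
\[
kR\geq m\bigl(\lambda(s)-h(\pi(x))-\varepsilon\bigr)\geq m\varepsilon.
\]
Take $\tau=\varepsilon/R$.
\end{proof}

By \eqref{eq:Ballay}, there are sections $s_n\in H^0(X,m_nL)$ with $\lambda(s_n)\to\zeta_1$. The functions $\varphi_n=\varphi_{s_n,\sigma}\circ\pi$ are $\theta$-psh and have supremum $0$. The current $\theta$ has continuous local potentials, so a subsequence converges in $L^1(M)$ to a $\theta$-psh function $\varphi\leq0$. Along this subsequence, the sub-mean value inequality gives
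\begin{equation}\label{eq:limsup}
\limsup\varphi_n\leq\varphi\quad\text{at every point of }M.
\end{equation}

\begin{Definition}
We call such a limit $\varphi$ an \emph{extremal function} at $\sigma$. Its \emph{contact set} is $C=\{\varphi=0\}$.
\end{Definition}

The set $C$ is compact, because $\varphi$ is non-positive and upper semicontinuous. We fix $(s_n)$, $\varphi$ and $C$ until the end of Section~\ref{sec:distribution}.

\begin{Proposition}\label{prop:contact}
\begin{enumerate}
\item One has $\widetilde S\subseteq C$.
\item One has
\[
(d+1)h(X)-\sum_{i=1}^{d+1}\zeta_i\;\geq\;\frac{n_\sigma}{(L^d)}\int_M(-\varphi)\,\theta^d .
\]
\item If $x\in\widetilde X(\overline K)$ and $h(\pi(x))<\zeta_1$, then $\varphi$ has a positive Lelong number at every conjugate of $x$ in $M$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Let $\nu$ be the weak limit on $M$ of the Galois orbits of a small generic sequence. For fixed $n$, almost all terms of this sequence lie outside $\dv(s_n)$. Every $\varphi_{s_n,v}$ is non-positive, and $-\varphi_n$ is lower semicontinuous. Hence \eqref{eq:point} gives
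\[
n_\sigma\int(-\varphi_n)\,d\nu\leq\zeta_1-\lambda(s_n).
\]
By \eqref{eq:limsup} and Fatou's lemma, $\int(-\varphi)\,d\nu=0$. Thus $\Supp\nu$ lies in the closed set $C$.

(2) For a prime divisor $Y$ of $X$, the definition of the minima gives $\zeta_i(Y)\geq\zeta_{i+1}$. Zhang's theorem on $Y$ therefore gives $d\,h(Y)\geq\zeta_2+\cdots+\zeta_{d+1}$. Inserting this in \eqref{eq:induction}, we obtain
\[
(d+1)h(X)\geq\lambda(s_n)+\frac{n_\sigma}{(L^d)}\int(-\varphi_n)\,\theta^d+\zeta_2+\cdots+\zeta_{d+1}.
\]
We conclude by \eqref{eq:limsup} and Fatou's lemma.

(3) Apply Lemma~\ref{lem:order} with $h(\pi(x))<t<\zeta_1$. For large $n$, the Lelong number of $\varphi_n$ at each conjugate of $x$ is at least $\tau$. Lelong numbers are upper semicontinuous under $L^1$ convergence, so the same holds for $\varphi$.
\end{proof}

\begin{Corollary}\label{cor:support}
Assume that one of the inequalities in \eqref{eq:Zhang} is an equality, or that $\mu_\sigma(S_\sigma)=1$. Then $\Supp\theta^d\subseteq C$. In particular, $\Supp\theta^d$ contains no conjugate of a point of height less than $\zeta_1$.
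\end{Corollary}

\begin{proof}
If the first inequality is an equality, then $\mu_\sigma(S_\sigma)=1$ by Yuan's theorem \cite{Yuan}. If $\mu_\sigma(S_\sigma)=1$, then $C$ has full $\theta^d$-measure by Proposition~\ref{prop:contact}(1). If the second inequality is an equality, the same follows from Proposition~\ref{prop:contact}(2). In every case the closed set $C$ contains $\Supp\theta^d$. The last assertion follows from Proposition~\ref{prop:contact}(3).
\end{proof}

\section{The cases of equality for smooth metrics}

\begin{Theorem}\label{thm:equality}
Assume that the metric is smooth at $\sigma$. The following conditions are equivalent.
\begin{enumerate}
\item $h(X)=\zeta_1$.
\item $(d+1)h(X)=\zeta_1+\cdots+\zeta_{d+1}$.
\item Some small generic sequence equidistributes towards $\mu_\sigma$.
\item $\mu_\sigma(S_\sigma)=1$.
\item $\zeta_1=\cdots=\zeta_{d+1}$.
\end{enumerate}
\end{Theorem}

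\begin{proof}
By \eqref{eq:Zhang}, condition (5) implies (1) and (2). Small generic sequences exist, since $X$ has only countably many closed subsets. Thus (1) implies (3) by Yuan's theorem, and (3) clearly implies (4).

Assume (2) or (4). By Corollary~\ref{cor:support} and (P1),
\[
\int_M\MA(\varphi)\geq\int_C\theta^d=\int_M\theta^d .
\]
By (P2), all Lelong numbers of $\varphi$ vanish. Since $\pi$ is surjective, Proposition~\ref{prop:contact}(3) shows that every algebraic point of $X$ has height at least $\zeta_1$. This is (5).
\end{proof}

\section{Distribution of small points}\label{sec:distribution}

\begin{Theorem}\label{thm:distribution}
Assume that the metric is smooth at $\sigma$ and that $\mu_\sigma(S_\sigma)>0$. Then for each place $v$ there is a probability measure $\nu_v$ such that $\delta_{x_k,v}\to\nu_v$ for every small generic sequence $(x_k)$. Moreover,
\[
\nu_\sigma=\frac{\mu_\sigma|_{S_\sigma}}{\mu_\sigma(S_\sigma)} .
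\]
\end{Theorem}

\begin{proof}
We work on $\widetilde X$ and write $L$ for $\pi^*L$, which is nef and big. Since $X$ is normal, the spaces of sections do not change. By Proposition~\ref{prop:contact}(1), we have $\theta^d(C)>0$.

Fix $t<t'<\zeta_1$ and $0<a<\theta^d(C)$. Let $V_m\subseteq H^0(\widetilde X,mL)$ be the $K$-span of the sections $s$ with $\lambda(s)\geq t'$. Supremum norms are submultiplicative, so $V_mV_{m'}\subseteq V_{m+m'}$. If $V_m\neq0$, choose a smooth modification $\rho:X'\to\widetilde X$ on which the base ideal of $V_m$ becomes $\mathcal O(-mE)$, and put $Q=\rho^*L-E$.

\begin{Claim}
There is $m$ for which $(Q^d)>a$.\end{Claim}

\begin{proof}
The function
\[
\psi_m=\frac1m\log\sup\bigl\{\|s\|_\sigma\;\big|\;s\in V_m\otimes_\sigma\CC,\ \|s\|_{\sigma,\sup}\leq1\bigr\}
\]
is $\theta$-psh and non-positive. The pull-back of $\theta+dd^c\psi_m$ to $X'$ is the sum of $[E]$ and a positive current with bounded potentials in the class of $Q$. Hence $\int\MA(\psi_m)=(Q^d)$.

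As $\psi_{km}\geq\psi_m$, the sequence $(\psi_{k!})$ increases almost everywhere to a $\theta$-psh function $\psi\leq0$. For large $n$ we have $s_n\in V_{m_n}$, so $\varphi_n\leq\psi$. It follows that $\varphi\leq\psi$, and thus $\psi=0$ on $C$. By (P3) and (P1),
\[
\liminf_k\int\MA(\psi_{k!})\geq\int\MA(\psi)\geq\theta^d(C)>a. \qedhere
\]
\end{proof}

\begin{Claim}\label{claim:approx}
For such an $m$, there is a semipositive adelic $\QQ$-line bundle $\overline Q{}'$ on $X'$ such that $Q'$ is ample, $\rho^*\overline L-\overline Q{}'$ is effective, and
\[
(Q'^{\,d})>a,\qquad \inf h_{\overline Q{}'}\geq t,\qquad c_1(\overline Q{}')_\sigma^d\leq(\rho^*\theta)^d .
\]
\end{Claim}

\begin{proof}
Choose a basis $b_1,\ldots,b_N$ of $V_m$ with $\lambda(b_i)\geq t'$. The functions
\[
g_v=-\max_i\varphi_{b_i,v}\circ\rho
\]
are non-negative Green functions for $E$, and they come from a model at almost all places. They define an effective adelic divisor $\overline E$. Put $\overline Q=\rho^*\overline L-\overline E$.

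The metric of $m\overline Q$ is the maximum metric attached to the generating sections $b_i$, with weights $\|b_i\|_{v,\sup}^{-1}$. It is therefore semipositive. As a section of $m\overline Q$, each $b_i$ has norm at most $\|b_i\|_{v,\sup}$ at $v$. At every point some $b_i$ generates $mQ$, so $\inf h_{\overline Q}\geq t'$.

Next we make the line bundle ample. As $Q$ is big, we can write $Q=A+F$, where $A$ is ample and $F$ is an effective $\QQ$-divisor. Give $A$ a semipositive adelic metric. The Green functions of $\overline F=\overline Q-\overline A$ are bounded below, and almost all of them are non-negative. After rescaling the metric of $A$ at finitely many places, $\overline F$ is effective. For a small rational $\eta>0$, the bundle
\[
\overline Q_\eta=\overline Q-\eta\overline F=(1-\eta)\overline Q+\eta\overline A
\]
has all the required properties except possibly the last one. Put $Q'=Q_\eta$ and $E'=E+\eta F$.

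Finally we change the metric at $\sigma$. Let $\chi$ be the weight on $Q'$ obtained from the weight of $\rho^*L$ by subtracting $\log|1_{E'}|$. It is continuous outside $E'$ and tends to $+\infty$ along $E'$. The weight of $\overline Q_\eta$ is at most $\chi$.

The psh weights below $\chi$ are uniformly bounded above on a fixed open set, hence everywhere. So they are all at most $\chi_0-1$ for some continuous weight $\chi_0$. Apply (P4) to $\min(\chi,\chi_0)$. It follows that the largest psh weight $P\chi\leq\chi$ is continuous, and that its Monge--Amp\`ere measure is carried by $\{P\chi=\chi\}$. If $\sigma$ is real, then $P\chi$ is invariant under complex conjugation.

Define $\overline Q{}'$ by replacing the weight of $\overline Q_\eta$ at $\sigma$ by $P\chi$. This does not decrease heights, and $\rho^*\overline L-\overline Q{}'$ is still effective. The function $u=P\chi-\chi$ is non-positive and $\rho^*\theta$-psh, and $\MA(u)=c_1(\overline Q{}')_\sigma^d$ is carried by $\{u=0\}$. By (P1), this measure is the restriction of $(\rho^*\theta)^d$ to $\{u=0\}$.
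\end{proof}

Apply Claim~\ref{claim:approx} to increasing sequences $t_n\to\zeta_1$ and $a_n\to\theta^d(C)$. Denote the resulting pairs by $(\rho_n,\overline Q_n)$. Both $Q_n$ and $\rho_n^*L$ are nef, and $\rho_n^*L-Q_n$ is effective. Siu's criterion for bigness \cite[Theorem~2.2.15]{Laz} therefore gives
\[
r_n\geq\frac{(Q_n^d)}{d\,(Q_n^{d-1}\cdot\rho_n^*L)}\geq\frac{a_1}{d\,(L^d)} .
\]
Moreover, $t_n\leq\inf h_{\overline Q_n}\leq\zeta_1$. Thus the theorem recalled in Conventions and terminology~\ref{cv:BS} applies. It gives equidistribution on $\widetilde X$ at every place, hence on $X$.

Let $\widetilde\nu$ be the limit measure on $M$. It is a weak limit of measures bounded by $\theta^d/a_n$, so $\widetilde\nu\leq\theta^d/\theta^d(C)$. Its support is $\widetilde S\subseteq C$. Therefore
\[
1=\widetilde\nu(\widetilde S)\leq\theta^d(\widetilde S)/\theta^d(C)\leq1 .
\]
Hence $\widetilde\nu=\theta^d|_{\widetilde S}/\theta^d(\widetilde S)$. Pushing forward by $\pi$ gives the formula for $\nu_\sigma$.
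\end{proof}

\section{Continuous metrics on curves}

In this section $d=1$, and the metric is only assumed to be continuous. An \emph{$\RR$-section} of $L$ is the product of a non-zero rational section of $L$ and an element of $K(X)^\times\otimes\RR$, such that the resulting divisor is effective. The definitions of Conventions and terminology~\ref{cv:sections} extend to $\RR$-sections with $m=1$. So do \eqref{eq:point} and \eqref{eq:induction}, by linearity.

\begin{Theorem}\label{thm:curve}
Assume that $\zeta_1>\zeta_2$. Then $2h(X)=\zeta_1+\zeta_2$ if and only if there is an $\RR$-section $s$ of $L$ with the following properties.
\begin{enumerate}
\item Every point of $\dv(s)$ has height $\zeta_2$.
\item For every place $v$, one has $\|s\|_v=\|s\|_{v,\sup}$ on $\Supp\mu_v$.
\end{enumerate}
\end{Theorem}

Condition (2) says that $-\varphi_{s,v}$ is the Green function of the compact set $\Supp\mu_v$ with poles along $\dv(s)$, as in capacity theory \cite{Rumely}.

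\begin{proof}
If $s$ exists, then \eqref{eq:induction} gives $2h(X)=\lambda(s)+\zeta_2$, and \eqref{eq:point} gives $\lambda(s)\leq\zeta_1$. Together with \eqref{eq:Zhang}, this proves the equality.

Conversely, assume the equality, and take sections $s_n$ with $\lambda(s_n)\to\zeta_1$. By \eqref{eq:induction},
\begin{equation}\label{eq:curve}
\sum_y w_y(s_n)\bigl(h(y)-\zeta_2\bigr)+\sum_v n_v\int(-\varphi_{s_n,v})\,d\mu_v=\zeta_1-\lambda(s_n)\longrightarrow0,
\end{equation}
where $y$ runs over the closed points. All terms on the left are non-negative.

Only finitely many closed points have height at most $(\zeta_1+\zeta_2)/2$. So the set $T$ of closed points of height $\zeta_2$ is finite and non-empty, and $h-\zeta_2$ has a positive lower bound outside $T$. Consequently
\begin{equation}\label{eq:tail}
\sum_{y\notin T}w_y(s_n)\bigl(1+|h(y)|\bigr)\longrightarrow0 .
\end{equation}
After passing to a subsequence, we have $w_y(s_n)\to w_y$ for each $y\in T$, and $\sum_{y\in T}w_y=1$.

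\begin{Claim}
There is an $\RR$-section $s$ with $\dv(s)=\deg(L)\sum_{y\in T}w_y[y]/\deg(y)$.
\end{Claim}

\begin{proof}
Put $j(y)=[y]/\deg(y)-L/\deg(L)\in\operatorname{Pic}^0(X)\otimes\RR$. The square root of the N\'eron--Tate height is a norm $|\cdot|$ on this finite-dimensional space. The class $j(y)$ is the average of the corresponding classes of the geometric points of $y$. Hence $|j(y)|\leq c(1+|h(y)|)$, with $c$ independent of $y$.

We have $\sum_y w_y(s_n)j(y)=0$ for every $n$. By \eqref{eq:tail}, it follows that $\sum_{y\in T}w_yj(y)=0$, which is the assertion.
\end{proof}

It remains to prove (2). Fix a place $v$ and a non-empty open set $W\subseteq X_v^{\an}$. Choose a probability measure $\kappa$ supported in $W$. Take it smooth if $v$ is archimedean, and take the Dirac mass at a point of type~2 otherwise. Then $\kappa$ is the normalized curvature of a continuous semipositive metric on $L_v$ (cf.\ \cite{Thuillier}). So there is a continuous function $f$ with $dd^cf=\deg(L)(\kappa-\mu_v)$.

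Let $b$ be one of the $s_n$, or $s$. Let $\delta_b$ be the probability measure on $X_v^{\an}$ defined by its divisor. Green's formula gives
\[
\int\varphi_{b,v}\,d\kappa-\int\varphi_{b,v}\,d\mu_v=\int f\,d\delta_b-\int f\,d\mu_v .
\]
For $b=s_n$, the left-hand side has a non-positive upper limit, by \eqref{eq:curve}. Since $\delta_{s_n}\to\delta_s$, we obtain
\[
\int\varphi_{s,v}\,d\kappa\leq\int\varphi_{s,v}\,d\mu_v .
\]
Take $W=\{\varphi_{s,v}>-\varepsilon\}$ and let $\varepsilon\to0$. This gives $\int\varphi_{s,v}\,d\mu_v=0$. As $\varphi_{s,v}\leq0$ and $\|s\|_v$ is continuous, (2) follows.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{Example}[Abelian varieties]
Let $X$ be a subvariety of an abelian variety, with the N\'eron--Tate height of a symmetric ample line bundle. Assume that $X$ contains a torsion point and is not a torsion coset. Then $\zeta_{d+1}=0<\zeta_1$ by the Bogomolov conjecture \cite{Ullmo,ZhBog}. By Theorem~\ref{thm:equality}, both inequalities in \eqref{eq:Zhang} are strict. Moreover, $S_\sigma\neq X_\sigma(\CC)$ for every archimedean $\sigma$. So there is a fixed non-empty open set which contains a vanishing proportion of the conjugates of the terms of every small generic sequence.
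\end{Example}

\begin{Example}[Tori]
Let $X\subseteq\PP^n$ be the closure of a subvariety of $\mathbb G_m^n$, with the Weil height. Assume that $X$ is not the closure of a torsion coset, and that it contains a torsion point $p$ of $\mathbb G_m^n$ as a smooth point. Then $h(p)=0<\zeta_1$ by \cite{ZhPos}. The metric is not smooth. However, $p\in\Supp\mu_\sigma$, so both inequalities are strict by Corollary~\ref{cor:support}.

To see that $p\in\Supp\mu_\sigma$, put $z_i=\log(x_i/p_i)$ near $p$. The function
\[
u=\max(0,\operatorname{Re}z_1,\ldots,\operatorname{Re}z_n)-\frac1{n+1}\sum_i\operatorname{Re}z_i
\]
is a local potential of the curvature, and $u\geq c|\operatorname{Re}z|$ for some $c>0$. Take a small $r\leq c/2$. On $X\cap\{|z|=r\}$, the pluriharmonic function $w=r^2+\operatorname{Re}\sum z_i^2$ equals $2|\operatorname{Re}z|^2$, so $w\leq u$ there. If $(dd^cu)^d$ vanished on $X\cap\{|z|<r\}$, the comparison principle would give $r^2=w(p)\leq u(p)=0$, which is absurd.
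\end{Example}

\begin{Example}[A disc]\label{ex:disc}
The smoothness hypothesis in Theorem~\ref{thm:equality} cannot be omitted. On $\PP^1_\QQ$, give the divisor $[\infty]$ the Green functions $\log^+|z|_p$ at the primes and $\log^+(|z|/2)$ at infinity. Then $h(\infty)=-\log2$, and all other points have non-negative height. The points $2\xi$, with $\xi$ a root of unity, have height $0$. Thus $\zeta_1=0$ and $\zeta_2=-\log2$, and \eqref{eq:induction} gives $2h(X)=-\log2$. The points $2\xi$ equidistribute towards $\mu_\infty$. So conditions (2) and (3) of Theorem~\ref{thm:equality} hold, while (5) fails.
\end{Example}

\begin{Example}[Contact sets of measure zero]
These examples are instances of the toric theory of \cite{BPRS}. On $\PP^1_\QQ$, give $[0]+[\infty]$ the Green functions $\log(|z|+|z|^{-1})$ at infinity and $\bigl|\log|z|_p\bigr|$ at the primes. Then $\zeta_1=\log2$, and $S_\infty$ is the unit circle, which has $\mu_\infty$-measure zero. Small points have Weil height tending to $0$, so they equidistribute.

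Now replace the Green function at $2$ by
\[
\max\bigl(0,\bigl|\log|z|_2\bigr|-\log2\bigr).
\]
The metric remains semipositive, and neither $\zeta_1$ nor $S_\infty$ changes. Put $\alpha=(1+\sqrt{-7})/(1-\sqrt{-7})$. The roots of unity $\xi$ and the points $\alpha\xi$ all have height $\log2$. Their $2$-adic absolute values are $1$ and $2^{\pm1}$ respectively, so equidistribution fails.
\end{Example}

We know no smooth metric with $0<\mu_\sigma(S_\sigma)<1$. The N\'eron--Tate height is a natural candidate.

\begin{Question}\label{question}
Let $X$ be a subvariety of positive dimension of an abelian variety, with a N\'eron--Tate height. Is $\mu_\sigma(S_\sigma)$ always positive?
\end{Question}

\end{document}
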